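\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Almost sure growth for the Euler equation]{Power variations and almost sure growth of the vorticity for the two-dimensional Euler equation}
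\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Euler equation in a disc or a periodic channel, started from a deterministic vorticity plus a Gaussian field of smoothness $s>0$. The normalized spatial power variations of the vorticity obey a degenerate law of large numbers, at all times simultaneously, whose limit is a moment of the gradient of the Lagrangian flow. A virial identity shows that this gradient grows at least linearly for every solution except rigid motions. Hence the Besov seminorm of order $s$ of the vorticity is almost surely bounded below by a multiple of $|t|^s$, and the laws of the vorticity at different times are mutually singular. A quantitative version of the argument shows that in the H\"older space of any order $\sigma>0$, almost every solution, in the sense of prevalence, has norm at least $t^{\sigma-o(1)}$ along a sequence of times. For these domains and spaces, this proves Yudovich's conjecture on the generic loss of smoothness, with ``generic'' meaning ``almost every''.
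\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a smooth two-dimensional domain, and let $\om$ solve the Euler equation in vorticity form,
\begin{equation}\label{euler}
\begin{cases}
\partial_t\om+u\cdot\nabla\om=0,\quad u=(-\partial_2\psi,\partial_1\psi),\quad \Delta\psi=\om & \text{in } \R\times D,\\
\psi=0 & \text{on } \R\times\partial D,\\
\om(0,\cdot)=\om_0 & \text{in } D.
\end{cases}
\end{equation}
H\"older norms of $\om(t)=\om(t,\cdot)$ that are finite at time $0$ remain finite. Yudovich conjectured that they are nevertheless unbounded in time for a substantial set of initial data; see \cite{Yud00} and the survey \cite{DE}. Our aim is to prove this for almost every initial datum. We take $\om_0=f+X$, where $f$ is deterministic and $X$ is a Gaussian field of smoothness $s>0$ (defined in \eqref{X}), and we examine the \emph{(normalized) power variation of order $p$},
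\begin{equation}\label{V}
V^h_p(w,e):=\int_{D_h}\biggl|\frac{\delta^k_{he}w(x)}{h^s}\biggr|^p\,\dd x,\qquad h>0,\quad e\in S^1,
\end{equation}
of the function $w=\om(t)$. Here $\delta_zw:=w(\cdot+z)-w$, $k:=\lceil s\rceil+1$ and $D_h:=\{x\in D:\dist(x,\partial D)>kh\}$. The associated Besov seminorm is $[w]_{s,p}:=\sup_{h,e}V^h_p(w,e)^{1/p}$.

The following special case gives an idea of the results.

\begin{theoremA}
Let $D$ be the unit disc or the periodic channel, and let $\om_0=f+X$.
\begin{enumerate}
\item[(i)] For every $\theta\in(0,1)$ there is $\eps_0>0$ such that, if $1<s<1+\eps_0$ and $f\in C^1(\overline D)$, then almost surely
\[
\lim_{T\to\infty}T^{-\theta}\sup_{0\le t\le T}\|\nabla\om(t)\|_{L^\infty}=\infty.
\]
\item[(ii)] Let $s>0$ be arbitrary, $p\ge\max(1,1/s)$ and $f\in C^\infty(\overline D)$. Almost surely, there is $c>0$ such that
\[
c|t|^s\le[\om(t)]_{s,p}<\infty\qquad\text{for all } t\in\R.
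\]
Moreover, the laws of $\om(t)$, $t\in\R$, are pairwise mutually singular.
\end{enumerate}
\end{theoremA}

There is no smallness, sign or symmetry assumption. Theorem~A is contained in Theorems~\ref{stretch}, \ref{LLN} and \ref{growth} and Corollary~\ref{cor1}.

The method comes from the work of Chong and Dalang \cite{CD} on parabolic stochastic PDEs. They found that when the variance of an increment is spread over many modes, the normalized norm of this \emph{single} increment becomes deterministic. After freezing the random coefficient, the limit displays that coefficient through the Weyl asymptotics of the spectrum. We apply this degenerate law of large numbers in space rather than in time, with the gradient of the Lagrangian flow as the coefficient. It turns stretching of the fluid into growth of the vorticity. The flow depends on all of $X$, so there is no filtration on which to condition. Instead we make the law of large numbers uniform over all possible frozen values. The second ingredient is deterministic: in the disc and in the channel, \emph{every} solution that is not a rigid motion stretches the fluid at a linear rate.

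Growth of the vorticity has a long history. Solutions with unbounded gradient were found in \cite{Yud00,MSY,Nad}, and solutions with superlinear, exponential and double exponential growth in \cite{Den,Zla,KS}. These results concern particular classes of data. Koch \cite{Koch} used rapidly oscillating perturbations to pass from Lagrangian stretching to instability in H\"older norms, and Shnirelman \cite{Shn} showed that the singular part of the flow map evolves monotonically. Drivas, Elgindi and Jeong \cite{DEJ} proved that twisting persists near stable steady states on annular domains. They deduced growth of order $t^{\sigma-}$ in $C^\sigma$ for Baire generic data in a small neighborhood of such a state. Recently, Alazard and Said \cite{AS} obtained loss of regularity in infinite time for a dense $G_\delta$ set of data, without closeness to a steady state. A dense $G_\delta$ set can have measure zero, so these theorems do not decide what happens for random data. On the probabilistic side, Bedrossian and Latocca \cite{BL} showed that many Gaussian measures on the torus are not invariant under \eqref{euler}. This leaves open whether such measures are quasi-invariant, as they are for many dispersive equations \cite{Tz}. Singularity was proved for a dispersionless model in \cite{OST}, also by means of the fine regularity of the samples.

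As far as we know, the results below are the first to give growth with probability one for a Gaussian measure that is not confined to a special class of flows, and the first to give mutual singularity for \eqref{euler}. In the disc and the channel they also extend the rate of \cite{DEJ} from a neighborhood of a steady state to the whole phase space (Corollary~\ref{cor2}). They do not cover the torus, general domains or $C^\infty$ data; see Section~\ref{compare}.

Throughout, $|M|$ is the operator norm of a matrix $M$ and $|D|$ is the area of $D$. We write $x^\perp=(-x_2,x_1)$, $x\wedge y=x^\perp\cdot y$ and $\langle n\rangle=(1+|n|^2)^{1/2}$. The constants $c,C\in(0,\infty)$ may change from line to line.

\section{Definitions and results}\label{sec2}

Let $\T=\R/2\pi\Z$. From now on, $D$ is either the \emph{channel} $\T\times(-1,1)$ or a smooth simply connected domain with $\overline D\subseteq(-\pi,\pi)^2$. In both cases we regard $D$ as a subset of $\T^2$. In the channel, \eqref{euler} is the Euler equation in the Galilean frame where the momentum vanishes.

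If $\sigma=m+\alpha$ with $m\in\{0,1,\dots\}$ and $0<\alpha\le1$, we put $\CC^\sigma:=C^{m,\alpha}(\overline D)$. For an integer $\sigma$, this space contains $C^\sigma(\overline D)$, and the two norms are equivalent there. Whenever convenient, we extend an element of $\CC^\sigma$ to $\T^2$ with a comparable norm.

For $\om_0\in\CC^\sigma$, equation \eqref{euler} has a unique global solution (Lemma~\ref{A1}). We denote its flow by $\Phi_t$, so that $\partial_t\Phi_t=u(t,\Phi_t)$ and $\Phi_0=\mathrm{id}$, and we put $\Psi_t:=\Phi_t^{-1}$. These maps preserve area, and $\om(t)=\om_0\circ\Psi_t$. A $2\times2$ matrix of determinant one has the same norm as its inverse, so
\begin{equation}\label{inverse}
|\nabla\Psi_t|\circ\Phi_t=|\nabla\Phi_t|\ge1.
\end{equation}
We write $u_0=u(0,\cdot)$ and $\bar\om=|D|^{-1}\int_D\om_0$.

\begin{definition}
The datum $\om_0$ is \emph{stretching} if there is $c>0$ such that $\int_D|\nabla\Phi_t|\ge c|t|$ for all $t\in\R$.
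\end{definition}

\begin{theorem}\label{stretch}
Let $\om_0\in\CC^\sigma$ for some $\sigma>0$. Then $\om_0$ is stretching in each of the following cases:
\begin{enumerate}
\item[(i)] $D$ is the unit disc and $\om_0$ is not constant;
\item[(ii)] $D$ is the channel and $\om_0\not\equiv0$;
\item[(iii)] $D$ is star-shaped with respect to the origin and $\|u_0\|_{L^2}>|\bar\om|\,\|x\|_{L^2(D)}$. This includes every nonzero $\om_0$ with $\bar\om=0$.
\end{enumerate}
\end{theorem}

Theorem~\ref{stretch} is proved in Section~\ref{sec3.1}. The data excluded in (i) and (ii) are rigid motions. Smooth circular flows and shear flows show that the linear rate cannot be improved.

We now introduce the random data. Let $(\phi_j)$ be a real orthonormal basis of eigenfunctions of $-\Delta$ on $\T^2$, with eigenvalues $\lambda_j$, and let $(g_j)$ be independent standard Gaussian variables. For $s>0$, put
\begin{equation}\label{X}
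X:=\sum_j(1+\lambda_j)^{-(s+1)/2}g_j\phi_j .
\end{equation}
This field is stationary, its Cameron--Martin space is $H^{s+1}(\T^2)$, and almost surely it belongs to $\CC^\sigma$ for all $\sigma<s$. For $p\ge1$, let
\begin{equation}\label{mp}
K_s:=\frac1{(2\pi)^2}\int_{\R^2}\frac{|\ee^{\mathrm i\eta_1}-1|^{2k}}{|\eta|^{2s+2}}\,\dd\eta,\qquad m_p:=K_s^{p/2}\,\E[|g_1|^p].
\end{equation}

\begin{theorem}\label{LLN}
Let $s>0$, $p\ge1$ and $\om_0=f+X$, where $f\in\CC^{s'}$ for some $s'>s$. Almost surely, for all $t\in\R$,
\begin{equation}\label{eq:LLN}
\lim_{h\to0}V^h_p(\om(t),e)=m_p\int_D|\nabla\Psi_t(x)e|^{ps}\,\dd x\qquad\text{uniformly in } e\in S^1.
\end{equation}
\end{theorem}

For a \emph{deterministic} diffeomorphism, limits of this type are known in spatial statistics \cite{AC}. In \eqref{eq:LLN}, the diffeomorphism is a function of the field that it deforms.

To state the consequences, let $\dd e$ be the uniform probability measure on $S^1$, and put $V_p(w):=\limsup_{n\to\infty}\int_{S^1}V^{1/n}_p(w,e)\,\dd e$.

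\begin{corollary}\label{cor1}
Under the hypotheses of Theorem~\ref{LLN}, statements (i) and (ii) below hold almost surely whenever $\om_0$ is stretching. In the disc and in the channel, they hold almost surely.
\begin{enumerate}
\item[(i)] If $ps\ge1$, there is $c>0$ such that $c|t|^s\le[\om(t)]_{s,p}<\infty$ for all $t\in\R$.
\item[(ii)] $V_p(\om(t))>V_p(\om_0)=m_p|D|$ for all $t\ne0$.
\item[(iii)] In the disc and in the channel, the laws $\mu_t$ of $\om(t)$, $t\in\R$, are pairwise mutually singular. Every probability measure on bounded vorticities that is invariant under \eqref{euler} is singular with respect to $\mu_0$.
\end{enumerate}
\end{corollary}

Theorem~\ref{LLN} and Corollary~\ref{cor1} are proved in Section~\ref{sec3.2}. They concern the exact regularity $s$ of the data. The next result gives growth strictly below that regularity, and it allows $f$ to be rougher than $X$.

\begin{theorem}\label{growth}
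Let $0<\theta<\sigma$. There is $\eps_0=\eps_0(\sigma,\theta,D)>0$ with the following property. Let $\sigma<s<\sigma+\eps_0$, $f\in\CC^\sigma$ and $\om_0=f+X$. Then, almost surely whenever $\om_0$ is stretching,
\begin{equation}\label{eq:growth}
\lim_{T\to\infty}T^{-\theta}\sup_{0\le t\le T}\|\om(t)\|_{\CC^\sigma}=\infty .
\end{equation}
In the disc and in the channel, \eqref{eq:growth} holds almost surely.
\end{theorem}

This leads to a statement in which no particular measure appears. Following \cite{HSY}, a Borel subset $B$ of a Banach space is \emph{shy} if some compactly supported probability measure gives mass zero to every translate of $B$. A set is \emph{prevalent} if its complement lies in a shy Borel set. In finite dimensions, prevalent means of full Lebesgue measure.

\begin{corollary}\label{cor2}
Let $D$ be the disc or the channel, and let $\sigma>0$. The set of $\om_0\in\CC^\sigma$ for which
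\[
\limsup_{t\to\infty}\frac{\log\|\om(t)\|_{\CC^\sigma}}{\log t}\ge\sigma
\]
is prevalent in $\CC^\sigma$ and contains a dense $G_\delta$ set.
\end{corollary}

Theorem~\ref{growth} and Corollary~\ref{cor2} are proved in Section~\ref{sec3.4}. The facts about \eqref{euler} that we need are collected in the Appendix.

\section{Proofs}

\subsection{Proof of Theorem~\ref{stretch}}\label{sec3.1}

We use the symplectic action of the fluid particles. That differences of actions force a map to have a large derivative is a known principle in symplectic geometry; see Polterovich \cite{Pol}. The additional point here is that, when the action is weighted by the vorticity, its time derivative has a sign by the Rellich--Pohozaev identity. By Lemma~\ref{A1}, $\psi(t)\in C^2(\overline D)$, which justifies the computations below.

\begin{proof}[Proof of (i) and (iii)]
Define
\[
\cA_t(a):=\int_0^t(x\cdot\nabla\psi-2\psi)(r,\Phi_r(a))\,\dd r,\qquad L(t):=\int_D(\om_0-\bar\om)\cA_t .
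\]
We have $x\wedge u=x\cdot\nabla\psi$, and $u\wedge v=-\nabla\psi\cdot v$ for all $v\in\R^2$. Therefore, for $j=1,2$,
\[
\partial_t(\Phi\wedge\partial_j\Phi)=\partial_j(\Phi\wedge\partial_t\Phi)+2\,\partial_t\Phi\wedge\partial_j\Phi=\partial_j\bigl[(x\cdot\nabla\psi-2\psi)\circ\Phi\bigr].
\]
Integration in time gives $\partial_j\cA_t=\Phi_t\wedge\partial_j\Phi_t-\Phi_0\wedge\partial_j\Phi_0$. So $|\nabla\cA_t|\le C|\nabla\Phi_t|$ by \eqref{inverse}. Since $\om_0-\bar\om$ is bounded and has mean zero, the Poincar\'e inequality in $L^1$ yields
\begin{equation}\label{Lupper}
|L(t)|\le C\|\om_0\|_{L^\infty}\int_D|\nabla\Phi_t| .
\end{equation}
It thus suffices to bound $L'$ below by a positive constant, since $L(0)=0$.

Because $\Phi_t$ preserves area and transports the vorticity,
\[
L'(t)=\int_D(\om-\bar\om)(x\cdot\nabla\psi-2\psi)\,\dd x .
\]
Let $n$ be the outer normal. Integrating by parts and using $\psi=0$ on $\partial D$, we find
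\[
\int_D\om\,x\cdot\nabla\psi=\frac12\int_{\partial D}(x\cdot n)|u|^2,\qquad
-\int_D\om\psi=\|u\|_{L^2}^2,\qquad
-2\int_D\psi=\int_Dx\wedge u .
\]
The first of these is the Rellich--Pohozaev identity in dimension two. Consequently,
\begin{equation}\label{virial}
L'(t)=\frac12\int_{\partial D}(x\cdot n)|u|^2+2\|u\|_{L^2}^2-2\bar\om\int_Dx\wedge u .
\end{equation}
In case (iii), $x\cdot n\ge0$. Conservation of energy then gives
\[
L'(t)\ge2\|u_0\|_{L^2}\bigl(\|u_0\|_{L^2}-|\bar\om|\,\|x\|_{L^2(D)}\bigr)>0 .
\]

In case (i), $x\cdot n=1$, and the circulation of $u$ along $\partial D$ equals $\pi\bar\om$. By the Cauchy--Schwarz inequality, $\int_{\partial D}|u|^2\ge\pi\bar\om^2/2$. Since $\int_D|x|^2=\pi/2$, we obtain from \eqref{virial} that
\[
L'(t)\ge2\Bigl(\|u\|_{L^2}^2-\bar\om\int_Dx\wedge u+\frac{\pi\bar\om^2}{8}\Bigr)=2\Bigl\|u-\frac{\bar\om}2x^\perp\Bigr\|_{L^2}^2 .
\]
Energy and angular momentum are conserved, so the right-hand side does not depend on $t$. It vanishes only if $\om_0\equiv\bar\om$.
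\end{proof}

\begin{proof}[Proof of (ii)]
Lift the flow $\Phi=(\Phi^1,\Phi^2)$ to $\R\times[-1,1]$, and let $\xi_t(a):=\Phi^1_t(a)-a_1$, which is a function on $\overline D$. This time we take
\[
\cA_t(a):=\int_0^t(x_2\partial_2\psi-\psi)(r,\Phi_r(a))\,\dd r,\qquad L(t):=\int_D\om_0\cA_t .
\]
Using $\partial_t\Phi=(-\partial_2\psi,\partial_1\psi)\circ\Phi$, we compute
\[
\partial_t(-\Phi^2\partial_j\Phi^1)=-\partial_j(\Phi^2\partial_t\Phi^1)+\partial_t\Phi^1\,\partial_j\Phi^2-\partial_t\Phi^2\,\partial_j\Phi^1=\partial_j\bigl[(x_2\partial_2\psi-\psi)\circ\Phi\bigr].
\]
So again $|\nabla\cA_t|\le C|\nabla\Phi_t|$. On the upper boundary, $x_2\partial_2\psi-\psi=-u_1$, and hence $\cA_t+\xi_t=0$ there. Furthermore, $\int_D\xi_t=0$ because $\int_Du_1=0$ at all times. Two applications of the Poincar\'e inequality give
\[
\|\cA_t\|_{L^1}\le\|\cA_t+\xi_t\|_{L^1}+\|\xi_t\|_{L^1}\le C\int_D|\nabla\Phi_t| ,
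\]
so \eqref{Lupper} holds. Finally, integration by parts yields
\[
\int_D\om\,x_2\partial_2\psi=\frac12\int_{\partial D}|u|^2+\frac12\int_D(u_2^2-u_1^2).
\]
Adding $-\int_D\om\psi=\|u\|^2_{L^2}$, we conclude that
\[
L'(t)=\frac12\int_{\partial D}|u|^2+\int_D\Bigl(\frac12u_1^2+\frac32u_2^2\Bigr)\ge\frac12\|u_0\|_{L^2}^2>0 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{LLN} and Corollary~\ref{cor1}}\label{sec3.2}

There are two steps. Lemma~\ref{freeze} replaces $\Psi_t$ by its linearization on small squares. Lemma~\ref{local} is a law of large numbers for $X$ that holds on all of these squares and for all increments at once. A \emph{dyadic square} is a cell of the partition of $\T^2$ into squares of side $2\pi2^{-j}$, for some $j\in\N$.

\begin{proof}[Proof of Theorem~\ref{LLN}]
Fix a realization for which the conclusion of Lemma~\ref{local} holds and $X\in\CC^\sigma$ for all $\sigma<s$. The rest of the argument is deterministic, so the exceptional set does not depend on $t$.

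Fix $t$. By Lemma~\ref{A1}, $\Psi:=\Psi_t$ and $\Phi_t$ belong to $\CC^{\sigma+1}$ for all $\sigma<s$. Put
\[
\zeta(y):=\nabla\Psi(\Phi_t(y))e,\qquad y\in\overline D .
\]
Uniformly in $e$, this function satisfies $c\le|\zeta|\le C$ and is H\"older continuous of order $\alpha_0:=\min(s,1)/2$.

Partition $\T^2$ into dyadic squares of side in $[h^{1/2},2h^{1/2})$. In each square $Q$ that meets $\overline D$, choose a point $y_Q\in Q\cap\overline D$, and let $\zeta_Q:=\zeta(y_Q)$. For small $h$, we have $|\zeta-\zeta_Q|\le h^{\alpha_0/4}$ on $Q\cap\overline D$. Also, $\delta^k_zf=o(|z|^s)$ uniformly. By Lemma~\ref{freeze}, uniformly in $e$, in $Q$ and in $x\in D_h$ with $\Psi(x)\in Q$,
\[
\delta^k_{he}\om(t)(x)=\delta^k_{h\zeta_Q}X(\Psi(x))+o(h^s).
\]
The change of variables $y=\Psi(x)$ preserves area. With Minkowski's inequality, it gives
\begin{equation}\label{frozen}
V_p^h(\om(t),e)^{1/p}=\Biggl(\sum_Q\int_{Q\cap\Psi(D_h)}\biggl|\frac{\delta^k_{h\zeta_Q}X(y)}{h^s}\biggr|^p\dd y\Biggr)^{1/p}+o(1).
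\end{equation}

For small $h$, the side of $Q$ exceeds $|h\zeta_Q|^{3/4}$. So by Lemma~\ref{local}, the integral over the whole of $Q$ equals $|Q|(m_p|\zeta_Q|^{ps}+o(1))$, uniformly in $Q$ and $e$. The squares that meet $D$ without being contained in $\Psi(D_h)$ lie within distance $Ch^{1/2}$ of $\partial D$. Their total area, and hence their contribution, tends to zero. The sum in \eqref{frozen} therefore converges, uniformly in $e$, to
\[
m_p\int_D|\zeta(y)|^{ps}\,\dd y=m_p\int_D|\nabla\Psi(x)e|^{ps}\,\dd x .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The difference of the values of $\om_0$ at two distinct points has a density. So $\om_0$ is almost surely nonconstant. By Theorem~\ref{stretch}, it is almost surely stretching in the disc and in the channel.

(i) The seminorm is finite because the convergence in \eqref{eq:LLN} is uniform in $e$ and $\om(t)$ is bounded. For every matrix $M$, we have $\int_{S^1}|Me|^{ps}\,\dd e\ge c|M|^{ps}$. Hence, by \eqref{eq:LLN}, \eqref{inverse} and Jensen's inequality,
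\[
[\om(t)]_{s,p}^p\ge V_p(\om(t))\ge c\int_D|\nabla\Phi_t|^{ps}\ge c\Bigl(\int_D|\nabla\Phi_t|\Bigr)^{ps}\ge c|t|^{ps}.
\]

(ii) Let $\det M=1$. Computing the area of $\{x:|Mx|\le1\}$ in polar coordinates gives $\int_{S^1}|Me|^{-2}\,\dd e=1$. As $x\mapsto x^{-ps/2}$ is strictly convex, it follows that $\int_{S^1}|Me|^{ps}\,\dd e\ge1$, with equality only if $M$ is a rotation. Thus $V_p(\om(t))\ge m_p|D|=V_p(\om_0)$.

Suppose that equality holds for some $t\ne0$. Then $\nabla\Phi_t$ is a rotation at every point. So $\Phi_t$ is holomorphic with a derivative of modulus one, and is therefore an orientation-preserving isometry $R$ of $D$. Equation \eqref{euler} is invariant under $R$, and $\om(t)=\om_0\circ R^{-1}$. By uniqueness, $\Phi_{t+r}=(R\circ\Phi_r\circ R^{-1})\circ R=R\circ\Phi_r$ for all $r$. Hence $\Phi_{nt}=R^n$ for all $n\in\N$, and $\om_0$ is not stretching.

(iii) Let $(S_t)$ be the group of solution maps from Lemma~\ref{A1}, and let $B$ be the Borel set $\{w:V_p(w)=m_p|D|\}$. By (ii), $\mu_0(B)=1$ and $\mu_t(B)=0$ for $t\ne0$. Applying the Borel bijection $S_{t'}$ shows that $\mu_{t'}$ and $\mu_{t'+t}$ are mutually singular. Next, $B':=B\setminus\bigcup_{n\ge1}S_{-n}B$ has $\mu_0$-measure one, and the sets $S_{-n}B'$, $n\ge0$, are pairwise disjoint. So every invariant probability measure gives mass zero to $B'$.
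\end{proof}

\subsection{The two lemmas behind Theorem~\ref{LLN}}\label{sec3.3}

The first lemma is the analogue of the degenerate law of large numbers in \cite{CD}. We replace the covariance computation used there by Gaussian concentration, which is strong enough for a union bound.

\begin{lemma}\label{local}
Let $p\ge1$. Almost surely,
\[
\lim_{z\to0}\ \sup_Q\ \biggl|\frac1{|Q|}\int_Q\biggl|\frac{\delta^k_zX(y)}{|z|^s}\biggr|^p\dd y-m_p\biggr|=0,
\]
where the supremum is over all dyadic squares of side at least $|z|^{3/4}$.
\end{lemma}

\begin{proof}
Write $z=|z|e$. The variance of $|z|^{-s}\delta^k_zX(y)$ does not depend on $y$ and equals
\[
v(z):=\frac{|z|^{-2s}}{(2\pi)^2}\sum_{n\in\Z^2}\frac{|\ee^{\mathrm in\cdot z}-1|^{2k}}{\langle n\rangle^{2s+2}}
=\frac{|z|^2}{(2\pi)^2}\sum_{\eta\in|z|\Z^2}\frac{|\ee^{\mathrm i\eta\cdot e}-1|^{2k}}{(|z|^2+|\eta|^2)^{s+1}} .
\]
Since $k\ge s+1$, the terms of this Riemann sum are at most $C\min(1,|\eta|^{-2s-2})$. By dominated convergence and rotation invariance of the limit, $v(z)\to K_s$ as $z\to0$.

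Let $Q$ have side at least $\frac12|z|^{3/4}$. Write $\|\cdot\|_{p,Q}$ for the $L^p$ norm with respect to normalized area on $Q$, and put $Y:=\||z|^{-s}\delta_z^kX\|_{p,Q}$. Then $\E[Y^p]=v(z)^{p/2}\,\E[|g_1|^p]\to m_p$. The concentration inequality for seminorms of Gaussian vectors \cite[Theorem~7.1]{Led} states that
\begin{equation}\label{conc}
\PP(|Y-\E[Y]|>r)\le2\ee^{-r^2/(2\ell^2)},\qquad \ell:=\sup\bigl\{\||z|^{-s}\delta^k_zw\|_{p,Q}:\|w\|_{H^{s+1}}\le1\bigr\}.
\end{equation}
Let $\|w\|_{H^{s+1}}\le1$. By the Cauchy--Schwarz inequality, $\||z|^{-s}\delta_z^kw\|_{L^\infty}\le v(z)^{1/2}\le C$. By Parseval's identity and the bound $|\ee^{\mathrm i\vartheta}-1|^k\le C|\vartheta|^{s+1}$, we also have $\||z|^{-s}\delta^k_zw\|_{L^2(\T^2)}\le C|z|$. The normalized $L^2$ norm on $Q$ is therefore at most $C|z|^{1/4}$. H\"older's inequality now gives $\ell\le C|z|^b$ with $b:=1/(2\max(p,2))$.

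It follows from \eqref{conc} that $|\E[Y^p]^{1/p}-\E[Y]|\le C\ell\to0$. So for every $\eps>0$ and all sufficiently small $z$, uniformly in $Q$,
\begin{equation}\label{tail}
\PP\bigl(|Y-m_p^{1/p}|>\eps\bigr)\le2\exp\bigl(-c\eps^2|z|^{-2b}\bigr).
\end{equation}

Let $\alpha_0=\min(s,1)/2$, and choose $B>1$ with $B\alpha_0>s$. Take a $2^{-nB}$-net of the annulus $\{2^{-n-1}\le|z|\le2^{-n}\}$, together with all dyadic squares of side at least $2^{-3(n+1)/4}$. This gives at most $C^n$ pairs $(z,Q)$. By \eqref{tail} and the Borel--Cantelli lemma, almost surely $Y\to m_p^{1/p}$ as $n\to\infty$, uniformly over these pairs. If $z$ is any point of the annulus and $z'$ is a nearest point of the net, then $|z|/|z'|\to1$ and, by the H\"older continuity of $X$,
\[
\|\delta^k_zX-\delta^k_{z'}X\|_{L^\infty}\le C2^{-nB\alpha_0}=o(|z|^s).
\]
The convergence thus extends to all $z$.
\end{proof}

The second lemma uses the fact that the flow has one more derivative than the vorticity.

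\begin{lemma}\label{freeze}
Suppose that, for all $\sigma<s$, the function $w$ is of class $\CC^\sigma$ on $\T^2$ and the map $\Psi\colon\overline D\to\overline D$ is of class $\CC^{\sigma+1}$. Let $\beta>0$. Then, as $h\to0$,
\[
\delta^k_{he}(w\circ\Psi)(x)=(\delta^k_{h\zeta}w)(\Psi(x))+o(h^s),
\]
uniformly in $x\in D_h$, $e\in S^1$ and $\zeta\in\R^2$ with $|\zeta-\nabla\Psi(x)e|\le h^\beta$.
\end{lemma}

\begin{proof}
We may assume that $\beta\le\min(s,1)/2$. Choose a noninteger $\sigma\in(s/2,s)$ so close to $s$ that $\sigma+\alpha\beta>s$, where $\alpha:=\min(\sigma,1)\ge\beta$. Put $y=\Psi(x)$. Near $y$, write $w=P+R$, where $P$ is the Taylor polynomial of $w$ at $y$ of degree $\lfloor\sigma\rfloor$.

Since $\deg P<k$, we have $\delta^k_{h\zeta}P=0$. Near $x$, the function $P\circ\Psi$ is bounded in $\CC^{\sigma+1}$, uniformly in $x$. As $k\ge\sigma+1$, this gives $\delta^k_{he}(P\circ\Psi)(x)=O(h^{\sigma+1})=o(h^s)$.

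For $y',y''$ within distance $Ch$ of $y$, the remainder satisfies
\[
|R(y')-R(y'')|\le Ch^{\sigma-\alpha}|y'-y''|^\alpha .
\]
For $\sigma<1$, this is the H\"older continuity of $w$. For $\sigma>1$, it follows from $|\nabla R|\le Ch^{\sigma-1}$. We apply it to $y'=\Psi(x+jhe)$ and $y''=y+jh\zeta$ for $0\le j\le k$. These points are at distance at most $Ch^{1+\beta}$. Hence the contributions of $R$ to the two differences in the lemma agree up to $O(h^{\sigma+\alpha\beta})=o(h^s)$.
\end{proof}

\subsection{Proof of Theorem~\ref{growth} and Corollary~\ref{cor2}}\label{sec3.4}

We stop the flow when its gradient first reaches a large value $\Lambda$. Up to that time, its higher derivatives are bounded by powers of $\Lambda$ (Lemma~\ref{A2}). The flow can therefore be frozen at a scale that is only polynomially small. At this scale $\om_0$ is rough along every segment (Lemma~\ref{rough}), and in particular along one that the flow compresses by a factor of order $\Lambda$.

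\begin{proof}[Proof of Theorem~\ref{growth}]
We first fix the parameters, all of which depend only on $\sigma$, $\theta$ and $D$. Choose a noninteger $\rho$ with $\max(\sigma-1,0)<\rho<\sigma$. Let $N$ be the exponent given by Lemma~\ref{A2} for this $\rho$ and $b=\sigma+2$. Choose $N_1$ such that
\begin{equation}\label{N1}
N_1\min(\rho,1)\ge N+2,\qquad N_1(\rho+1-\sigma)\ge N+\sigma .
\end{equation}
Put $m:=\lceil\sigma\rceil-1$, $M:=m(\lfloor\rho\rfloor+1)+1$ and $\eps_0:=(\sigma-\theta)/N_1$.

Given $s\in(\sigma,\sigma+\eps_0)$, pick $s'\in(s,\sigma+\eps_0)$. Fix a realization such that $\om_0\in\CC^\sigma$, the conclusion of Lemma~\ref{rough} holds for $s'$ and $M$, and $\int_D|\nabla\Phi_t|\ge c_0|t|$ for some $c_0>0$ and all $t$. For large $T$, put
\[
\Lambda:=\frac{c_0T}{|D|},\qquad K:=\sup_{0\le t\le T}\|\om(t)\|_{\CC^\sigma}.
\]
We claim that
\begin{equation}\label{claim}
K\ge c\Lambda^{\sigma-N_1(s'-\sigma)}
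\end{equation}
with $c>0$ independent of $T$. The exponent is larger than $\theta$, so this will prove \eqref{eq:growth}.

We may assume that $K\le\Lambda^\sigma$. Since $\|\nabla\Phi_T\|_{L^\infty}\ge\Lambda$, there is a first time $T_*\in(0,T]$ at which $\|\nabla\Phi_t\|_{L^\infty}=\Lambda$. For large $T$, we have $T\le\Lambda^b$ and, by Lemma~\ref{A1}, $\|u(t)\|_{\CC^{\rho+1}}\le CK\le\Lambda^b$ on $[0,T]$. By Lemma~\ref{A2}, the map $\Phi:=\Phi_{T_*}$ satisfies
\begin{equation}\label{poly}
\|\nabla\Phi\|_{\CC^\rho}\le\Lambda^N .
\end{equation}

Choose $a_0\in\overline D$ with $|\nabla\Phi(a_0)|=\Lambda$. As $\det\nabla\Phi=1$, there is $e\in S^1$ with $|\nabla\Phi(a_0)e|=1/\Lambda$. Let $r:=\Lambda^{-N_1}$. Since $\partial D$ is smooth, there is $a\in D$ with $|a-a_0|\le Cr$ and $\dist(a,\partial D)\ge2r$. Consider the curve
\[
\gamma(\tau):=\Phi(a+\tau e),\qquad0\le\tau\le r .
\]
By \eqref{poly} and \eqref{N1}, for large $T$,
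\begin{equation}\label{short}
|\gamma'(\tau)|\le\Lambda^{-1}+C\Lambda^Nr^{\min(\rho,1)}\le2\Lambda^{-1},\qquad\text{so that}\qquad|\gamma(\tau)-\gamma(0)|\le\frac{2r}{\Lambda} .
\end{equation}
Let $\Gamma$ be the Taylor polynomial of $\gamma$ at $0$ of degree $\lfloor\rho\rfloor+1$. Again by \eqref{poly} and \eqref{N1},
\begin{equation}\label{taylor}
|\gamma(\tau)-\Gamma(\tau)|\le C\Lambda^Nr^{\rho+1}\le C(r/\Lambda)^\sigma .
\end{equation}

Let $P$ be the Taylor polynomial of $\om(T_*)$ at $\gamma(0)$ of degree $m$. Then $|\om(T_*,x)-P(x)|\le CK|x-\gamma(0)|^\sigma$, and $P$ has Lipschitz constant at most $CK$ on the unit ball around $\gamma(0)$. Since $\om_0(a+\tau e)=\om(T_*,\gamma(\tau))$, the bounds \eqref{short} and \eqref{taylor} give
\[
\max_{0\le\tau\le r}|\om_0(a+\tau e)-P(\Gamma(\tau))|\le CK(r/\Lambda)^\sigma .
\]
The polynomial $P\circ\Gamma$ has degree less than $M$. So for large $T$, the left-hand side is at least $r^{s'}$ by Lemma~\ref{rough}. This proves \eqref{claim}.

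The last assertion of the theorem follows from Theorem~\ref{stretch}, because $\om_0$ is almost surely nonconstant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
For $\theta\in(0,\sigma)$ and $n\in\N$, let
\[
B_{\theta,n}:=\bigl\{\om_0\in\CC^\sigma:\|\om(t)\|_{\CC^\sigma}\le n(1+t)^\theta\text{ for all }t\ge0\bigr\}.
\]
This set is closed, by Lemma~\ref{A1}(iii) and the lower semicontinuity of the $\CC^\sigma$ norm under convergence in $L^2$. Choose $s$ as in Theorem~\ref{growth}. Then $\PP(f+X\in B_{\theta,n})=0$ for every $f\in\CC^\sigma$.

For $\sigma<\sigma'<s$, closed balls of $\CC^{\sigma'}$ are compact in $\CC^\sigma$, and one of them contains $X$ with positive probability. Conditioning on this event gives a compactly supported probability measure that vanishes on all translates of $B_{\theta,n}$. So $B_{\theta,n}$ is shy.

Shy sets have empty interior, and countable unions of shy sets are shy \cite{HSY}. Hence the complement of the union of the $B_{\theta,n}$, over rational $\theta$ and $n\in\N$, is a prevalent dense $G_\delta$ set. Each of its elements has the stated property.
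\end{proof}

\subsection{The lemma behind Theorem~\ref{growth}}\label{sec3.5}

We combine the argument of Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK} for the nowhere differentiability of Brownian motion with local nondeterminism in the sense of Pitt \cite{Pitt}.

\begin{lemma}\label{rough}
Let $f$ be H\"older continuous on $\T^2$, and let $s'>s$ and $M\in\N$. Almost surely, there is $r_0>0$ such that
\[
\max_{0\le\tau\le r}|(f+X)(a+\tau e)-P(\tau)|\ge r^{s'}
\]
for all $r\le r_0$, $a\in\T^2$, $e\in S^1$ and all polynomials $P$ of degree less than $M$.
\end{lemma}

\begin{proof}
Let $x\in\T^2$ and $0<h<1$. Take a smooth bump function $\chi$ that vanishes outside the open ball of radius $h$ around $x$, with $\chi(x)=1$ and $\|\chi\|_{H^{s+1}}\le Ch^{-s}$. If the finitely many points $x_j$ lie outside this ball and $c_j\in\R$, then by \eqref{X} and the Cauchy--Schwarz inequality,
\[
1=\chi(x)-\sum_jc_j\chi(x_j)\le\|\chi\|_{H^{s+1}}\Var\Bigl(X(x)-\sum_jc_jX(x_j)\Bigr)^{1/2}.
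\]
So the conditional variance of $X(x)$ given the $X(x_j)$ is at least $ch^{2s}$.

Fix $s''\in(s,s')$. Let $\alpha>0$ be a deterministic H\"older exponent of $f+X$. Choose $B$ with $B\alpha>s''$, and then $n\in\N$ with $n(s''-s)>3B$. Put
\[
Z_h(a,e):=\max_{1\le i\le n}\bigl|\delta^M_{he}(f+X)(a+ihe)\bigr| .
\]
The $i$th difference contains $X(a+(i+M)he)$ with coefficient one. For small $h$, all other points that occur in the first $i$ differences are at distance at least $h$ from $a+(i+M)he$. Successive conditioning and the bound on Gaussian densities therefore give, whatever the values of $f$,
\[
\PP\bigl(Z_h(a,e)\le2h^{s''}\bigr)\le\bigl(Ch^{s''-s}\bigr)^n .
\]

An $h^B$-net of $\T^2\times S^1$ can be chosen with at most $Ch^{-3B}$ points. By the Borel--Cantelli lemma, almost surely $Z_h>2h^{s''}$ on the whole net, for all sufficiently small $h$ of the form $2^{-j}$. Moving to a nearest point of the net changes $Z_h$ by $O(h^{B\alpha})=o(h^{s''})$. So for all such $h$ that are small enough, $Z_h(a,e)>h^{s''}$ for every $a$ and $e$.

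Given a small $r$, choose $h=2^{-j}$ with $(n+M)h\le r<2(n+M)h$. Differences of order $M$ annihilate $P$. The maximum in the lemma is thus at least $2^{-M}h^{s''}$, which exceeds $r^{s'}$ when $r$ is small.
\end{proof}

\subsection{Theorems~\ref{LLN} and \ref{growth} compared}\label{compare}

\begin{remark}
In Theorem~\ref{LLN}, we let $h\to0$ at a fixed time, so the scale at which the flow can be frozen plays no role. This is why Corollary~\ref{cor1} gives growth at every time and for every $s>0$. In a norm of order $\sigma<s$, an increment of size $r$ loses a factor $r^{s-\sigma}$, and $r$ has to be quantified. The stopping time $T_*$ keeps $r$ polynomially small. The price is the supremum over time in \eqref{eq:growth} and the condition that $s$ be close to $\sigma$. We do not prove that $\|\nabla\om(t)\|_{L^\infty}$ is almost surely unbounded when $s$ is large, and we have no result for $C^\infty$ data.
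\end{remark}

\begin{remark}
The shape of $D$ enters only through Theorem~\ref{stretch}. Our proof of that theorem needs an expanding vector field, namely $x$ or $(0,x_2)$, and the torus has none. By part (iii) of the theorem, the conclusions of Corollary~\ref{cor1}(i), (ii) and of Theorem~\ref{growth} hold in every smooth star-shaped domain, for almost all data in an open cone that contains the nonzero data of zero circulation. We do not know whether almost every datum is stretching on the torus or in a general domain.
\end{remark}

\appendix
\section{The flow map}

The first lemma is classical. We refer to \cite{Kato,Yud63,MP}; the bound on $u$ is the Schauder estimate for the Dirichlet problem.

\begin{lemma}\label{A1}
Let $\om_0\in\CC^\sigma$, and let $\rho\in(0,\sigma]$ be a noninteger.
\begin{enumerate}
\item[(i)] Equation \eqref{euler} has a unique global solution with bounded vorticity, and $\om(t)=\om_0\circ\Psi_t$. The maps $\Phi_t$ and $\Psi_t$ are area-preserving diffeomorphisms of $\overline D$. Locally uniformly in $t$, they are bounded in $\CC^{\rho+1}$ and $\om(t)$ is bounded in $\CC^\sigma$. The functions $\nabla u$ and $\nabla\Phi$ are continuous on $\R\times\overline D$, and $\|u(t)\|_{\CC^{\rho+1}}\le C(\rho,D)\|\om(t)\|_{\CC^\rho}$.
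\item[(ii)] The quantities $\int_D\om$ and $\|u\|_{L^2}$ are conserved. In the disc, so is $\int_Dx\wedge u$.
\item[(iii)] The solution maps $S_t\colon\om_0\mapsto\om(t)$ extend to a group on $L^\infty(D)$. Each $S_t$ is continuous for the $L^2$ norm on bounded subsets of $L^\infty(D)$.
\end{enumerate}
\end{lemma}

Borel sets of bounded vorticities are always understood with respect to the $L^2$ norm. In the next lemma, it matters that the bound is polynomial in $\Lambda$. Gronwall's inequality would only give an exponential one.

\begin{lemma}\label{A2}
Let $\rho>0$ be a noninteger and $b\ge1$. There is $N=N(\rho,b,D)$ with the following property. If $\Lambda\ge2$, $0\le T\le\Lambda^b$, and
\[
\|\nabla\Phi_t\|_{L^\infty}\le\Lambda,\qquad\|u(t)\|_{\CC^{\rho+1}}\le\Lambda^b\qquad\text{for }0\le t\le T,
\]
then $\|\nabla\Phi_T\|_{\CC^\rho}\le\Lambda^N$.
\end{lemma}

\begin{proof}
Write $F=\nabla\Phi$ and $U=(\nabla u)\circ\Phi$, so that $\partial_tF=UF$ and $F_0=I$. For fixed $a$, the solution of $\partial_tY=U_t(a)Y+R_t$ with $Y_0=0$ is $Y_t=F_t(a)\int_0^tF_r(a)^{-1}R_r\,\dd r$. Since $|F^{-1}|=|F|\le\Lambda$,
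\begin{equation}\label{duhamel}
\sup_{t\le T}|Y_t|\le\Lambda^{b+2}\sup_{t\le T}|R_t| .
\end{equation}

For a multi-index $\nu$ with $|\nu|\le\lfloor\rho\rfloor$, we have $\partial_t\partial^\nu F=U\partial^\nu F+R^\nu$. Here $R^0=0$, and in general $R^\nu$ is a universal polynomial in the entries of $(\nabla^ju)\circ\Phi$, $j\le|\nu|+1$, and of $\partial^{\nu'}F$, $|\nu'|<|\nu|$. By \eqref{duhamel} and induction on $|\nu|$, all of these derivatives of $F$ are bounded by fixed powers of $\Lambda$. Constants are absorbed because $\Lambda\ge2$.

Finally, let $|\nu|=\lfloor\rho\rfloor$ and $a,a'\in\overline D$. The difference $Y=\partial^\nu F(a)-\partial^\nu F(a')$ vanishes at time $0$ and solves the linear equation above with
\[
R=R^\nu(a)-R^\nu(a')+\bigl(U(a)-U(a')\bigr)\partial^\nu F(a').
\]
By the hypotheses and the bounds just obtained, $|R|$ is at most a fixed power of $\Lambda$ times $|a-a'|^{\rho-\lfloor\rho\rfloor}$. One more application of \eqref{duhamel} completes the proof.
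\end{proof}

\end{document}
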